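\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\re}{Re}

\title{Structural Stability of the Jouanolou Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent {\bf Abstract:}
Alvarez and Deroin have recently shown, with the help of a computer, that the Jouanolou foliation of degree two on the complex projective plane is structurally stable and has no dense leaf. We prove both statements in every degree $d\geq 2$, with no use of a computer. Hence in no such degree is the generic foliation of the plane minimal, ergodic or topologically rigid.

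\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction.}\label{sec:intro}

The holomorphic foliations of degree $d$ on $\P^2$ form a Zariski open subset $\Fol_d$ of a projective space of dimension $d^2+4d+2$. A foliation is called {\it structurally stable} if every nearby element of $\Fol_d$ is conjugate to it by a homeomorphism of $\P^2$, and {\it minimal} if all its leaves are dense. For $d\geq 2$ the classical results point away from stability:
\begin{itemize}
\item by theorems of Khudai-Verenov and Ilyashenko, a generic foliation with an invariant line is topologically rigid, and its leaves outside that line are dense (cf. \cite{IY});
\item by a theorem of Loray and Rebelo \cite{LR}, $\Fol_d$ contains a nonempty open set of minimal, ergodic and topologically rigid foliations.
\end{itemize}
The first result does not apply to a generic element of $\Fol_d$, which has no invariant algebraic curve. Jouanolou \cite{Jo} proved this by studying the foliation $\cJ_d$ induced by the vector field
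\begin{equation}\label{eq:jou}
J=x_2^d\frac{\partial}{\partial x_1}+x_3^d\frac{\partial}{\partial x_2}+x_1^d\frac{\partial}{\partial x_3}.
\end{equation}

It is an old problem to decide whether density of leaves and rigidity are generic in $\Fol_d$ (see \cite{Il,LR}). In degree two it was settled by Alvarez and Deroin \cite{AD}. They proved that $\cJ_2$ is structurally stable, and that an open subset of $\P^2$ is fibered by its leaves over the Klein quartic. Their proof depends on an inequality that is verified by computer. To our knowledge, for $d\geq 3$ no structurally stable foliation was known, and neither was an open set of foliations without dense leaves. Our main result is

\begin{thm}\label{main-thm}
Let $d\geq 2$. Every foliation $\cF\in\Fol_d$ sufficiently close to $\cJ_d$ has the following properties:
\begin{itemize}
\item There is a homeomorphism of $\P^2$ mapping the leaves of $\cJ_d$ onto the leaves of $\cF$. It can be chosen to tend to the identity as $\cF$ tends to $\cJ_d$.
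\item There are an open set $D\subset\P^2$ and a holomorphic submersion from $D$ onto a compact Riemann surface $B$ of genus $d(d+1)/2$, each fiber of which is an entire leaf of $\cF$, biholomorphic to the disc. In particular no leaf of $\cF$ is dense.
\end{itemize}
Moreover, for $\cF=\cJ_d$ the surface $B$ is isomorphic to the plane curve
$$x_1^{d+1}x_2+x_2^{d+1}x_3+x_3^{d+1}x_1=0.$$
\end{thm}

These foliations are not ergodic, because disjoint discs in $B$ have disjoint invariant preimages. They are not topologically rigid, because $\dim\Fol_d>\dim PGL_3$. Together with \cite{LR}, this shows that in every degree $d\geq2$ both the minimal and the non-minimal foliations have nonempty interior.

The framework is that of \cite{AD}. One lifts the foliation to a divergence free vector field on $\C^3$ and follows the gradient of a norm along its orbits, as was done for linear fields in \cite{CKP}. The two conditions of Definition \ref{def:adapted}, the description of $D$ as a basin of this gradient, and the principle that the two conditions imply stability are due to Alvarez and Deroin. They work with the Hermitian norm, and also consider $\ell^p$ norms in numerical experiments in low degree. The new point is that for the $\ell^{d+1}$ norm the required estimate reduces to an elementary inequality between the sides of a triangle, valid for all $d$. Since our norm is not Hermitian, we give a complete proof of stability. It uses the homotopy method together with an expansion argument in the spirit of \cite{Su}. Continuous vector fields preserving a foliation were studied in \cite{GGS}.

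The paper is organized as follows. Section \ref{sec:basic} introduces vector fields adapted to a norm and constructs the fibration $D\to B$. In Section \ref{sec:ex} we show that the Jouanolou fields are adapted, and we identify their curves $B$. In Section \ref{sec:thm} we prove that adapted fields define stable foliations, which completes the proof of Theorem \ref{main-thm}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic properties}\label{sec:basic}

\subsection{Global properties.}

Throughout the paper $d\geq 2$, $R$ is the radial vector field of $\C^3$, and $\|\cdot\|$ is the Hermitian norm. We denote by $\cV_d$ the space of divergence free vector fields on $\C^3$ whose coefficients are homogeneous polynomials of degree $d$. Every element of $\Fol_d$ is induced by some $V\in\cV_d$, unique up to a scalar, and this identifies $\Fol_d$ with an open subset of the projectivization of $\cV_d$. The singular points of the foliation are the points $[x]$ with $V(x)\in\C x$. A function $f$ is {\it homogeneous of degree $m$} if $f(cx)=c^mf(x)$ for all $c\in\C^*$.

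The orbits of $V$ are Riemann surfaces, and each carries a holomorphic form $dt$ with $dt(V)=1$. Along an orbit, the derivations $V$ and $\overline V$ are $\partial/\partial t$ and $\partial/\partial\bar t$. Scalar multiplication permutes the orbits. Those lying over a given leaf are the horizontal curves of a flat connection on a principal $\C^*$-bundle. So each of them maps onto the leaf, and any two differ by a scalar.

\begin{defn}\label{def:adapted}
A {\it gauge} is a plurisubharmonic function $u:\C^3\setminus\{0\}\to\R$ of class $C^2$ such that $u(cx)=u(x)+\log|c|$. A field $V\in\cV_d$ is {\it adapted} to $u$ if:
\begin{itemize}
\item[(C)] $|VVu|<V\overline Vu$ at every point where $Vu=0$;
\item[(S)] whenever $V(x)=\nu x$ and $x\neq0$, we have $\nu\neq 0$ and the eigenvalues of $\nu^{-1}DV(x)$ are $d$, $1-\alpha$, $1-\beta$, with $\re\alpha>0$, $\re\beta>0$ and $\alpha/\beta\notin\R$.
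\end{itemize}
\end{defn}

\begin{rem}\label{rem:open}
Condition (C) says that the critical points of $u$ along the orbits are nondegenerate minima. By (S) the singular points in $\P^2$ are nondegenerate, so $V$ defines a foliation of degree $d$. Since $DV$ has trace zero,
\begin{equation}\label{eq:trace}
\alpha+\beta=d+2.
\end{equation}
By compactness of $\P^2$, the fields adapted to a given gauge form an open subset of $\cV_d$. The constants in this section are locally uniform on that subset.
\end{rem}

For the rest of the section $V$ is adapted to $u$, and $\cF$ is its foliation.

\begin{lem}\label{lem:omega}
The form $\omega_x(\xi)=\det(x,V(x),\xi)$, which defines $\cF$, is invariant under the flow of $V$.
\end{lem}

\begin{proof}
It is the contraction of $dx_1\wedge dx_2\wedge dx_3$ with $R$ and $V$. The volume form is invariant, and $[V,R]=(1-d)V$.
\end{proof}

The function $\varphi=Vu$ is homogeneous of degree $d-1$. We set
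$$
\sigma=|\varphi|\,e^{-(d-1)u},\qquad \tau=-\overline\varphi\,e^{-2(d-1)u}.
$$
Then $\sigma$ is a continuous function on $\P^2$, and $\tau$ is homogeneous of degree $1-d$. We call {\it descent} the real flow $\Phi_s$ of the equation $dx/ds=\tau(x)V(x)$. It is complete and of class $C^1$, and it commutes with scalars, so it also acts on $\P^2$. On each orbit of $V$ it is the negative gradient flow of $u$ for a conformal metric, and
\begin{equation}\label{eq:du}
\frac{du}{ds}=-2\sigma^2.
\end{equation}

\begin{lem}\label{lem:decay}
There are positive constants $\sigma_0$, $c_0$, $C$ such that $d\sigma^2/ds\leq-2c_0\sigma^2$ wherever $\sigma\leq\sigma_0$, and
\begin{equation}\label{eq:decay}
\sigma(\Phi_sx)\,e^{(d+2)u(\Phi_sx)}\leq Ce^{-c_0s}\,e^{(d+2)u(x)}
\qquad\mbox{for all } x\neq0,\ s\geq0.
\end{equation}
\end{lem}

\begin{proof}
We have $d\varphi/ds=\tau\,VVu+\overline\tau\,V\overline Vu$. Together with (\ref{eq:du}) this gives
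$$
\frac{d\sigma^2}{ds}\leq-2\mu\sigma^2+4(d-1)\sigma^4,\qquad
\mu=e^{-2(d-1)u}\big(V\overline Vu-|VVu|\big).
$$
The function $\mu$ is continuous on $\P^2$, and by (C) it is positive where $\sigma=0$. This proves the first assertion. While $\sigma\geq\sigma_0$, the function $u$ decreases at rate at least $2\sigma_0^2$. Once $\sigma\leq\sigma_0$, the function $\sigma$ decays exponentially and $u$ does not increase. This gives (\ref{eq:decay}), after decreasing $c_0$.
\end{proof}

Let $B\subset\P^2$ be the zero set of $\sigma$. Let $D\subset\P^2$ be the open set of points whose descent trajectory, for $s\geq 0$, meets $\{\sigma<\sigma_0\}$. Thus $\sigma\geq\sigma_0$ outside $D$.

\begin{prop}\label{prop:fatou}
The set $B$ is a compact $C^1$ surface, disjoint from the singular set and transverse to $\cF$, with Euler characteristic $-(d-1)(d+2)$. The set $D$ is the union of the leaves that meet $B$. Each of these leaves meets $B$ once and is biholomorphic to the disc. The resulting map $D\to B$ is a holomorphic submersion, for the complex structure that the local first integrals of $\cF$ induce on $B$.
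\end{prop}

\begin{proof}
If $V(x)=\nu x$ then $\varphi(x)=\nu/2\neq0$, so $B$ contains no singular point. View $\varphi$ as a $C^1$ section of $\cO(d-1)$. At a point of $B$ its derivative along the leaf is $t\mapsto (VVu)\,t+(V\overline Vu)\,\bar t$. By (C) this is an isomorphism reversing the orientation. Hence $B$ is a transverse surface, and with its transverse complex orientation it is homologous to $-(d-1)$ times a line. Its tangent bundle is the restriction of the normal bundle $\cO(d+2)$ of $\cF$. This gives the Euler characteristic, and shows that $B$ is not empty.

Let $[x]\in D$. Along $\Phi_sx$ the function $\sigma$ eventually decays exponentially. So $u$ is bounded below, the trajectory has finite length, and it converges inside the orbit $L$ of $x$ to a critical point $b$ of $u|_L$. Since $b$ is a nondegenerate minimum, its basin $L_b\subset L$ is open and is an increasing union of discs.

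We claim that $L_b$ is closed in $L$. If $y$ lies in its closure, then $u(\Phi_sy)\geq u(b)$ for all $s\geq0$. By (\ref{eq:du}) this forces $[y]\in D$, so $y$ lies in some basin $L_{b'}$. This basin is open and therefore meets $L_b$, so $b'=b$. It follows that $L=L_b$. Thus $L$ is simply connected, lies over $D$, and has $b$ as its only critical point. If $cL=L$ then $cb=b$, so $c=1$. Hence $L$ projects isomorphically onto a leaf, and this leaf meets $B$ once.

Let $t$ be the primitive of $dt$ on $L$ that vanishes at $b$. For $x\in L$, split its descent trajectory at the first time when $\sigma\leq\sigma_0$. We obtain
$$
|t(x)|\leq\int_0^\infty\sigma e^{-(d-1)u}\,ds
\leq\frac1{2\sigma_0}\int_{u(b)}^\infty e^{-(d-1)v}\,dv+\frac{\sigma_0}{c_0}\,e^{-(d-1)u(b)}.
$$
So $L$ carries a nonconstant bounded holomorphic function, and it is a disc. Finally, each leaf in $D$ meets $B$ only once, so the map $D\to B$ is locally given by holonomy. It is therefore a holomorphic submersion.
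\end{proof}

\subsection{Local properties.}\label{sub:local}

Let $[x_0]$ be a singular point, with $V(x_0)=\nu x_0$. By (S) the three eigenvalues of $DV(x_0)$ are distinct. Complete $x_0$ to a basis $x_0,v_1,v_2$ of eigenvectors. Write the points near the line $\C x_0$ as $c\,(x_0+y_1v_1+y_2v_2)$, and put $r^2=|y_1|^2+|y_2|^2$. The field $U=V/(\nu c^{d-1})$ satisfies
\begin{equation}\label{eq:normal}
Uc=c\,(1+O(r^2)),\qquad Uy_1=-\alpha y_1+O(r^2),\qquad Uy_2=-\beta y_2+O(r^2).
\end{equation}

\begin{lem}\label{lem:repel}
The descent trajectory $\{\Phi_sp:s\geq0\}$ of a regular point $p\in\P^2$ stays in a compact set of regular points.
\end{lem}

\begin{proof}
Near a singular point we have $\tau V=-a(y)U$, where $a$ is continuous. Moreover $a(0)>0$, because $\varphi=\nu c^{d-1}/2$ for $y=0$. Along the descent,
$$
dr^2/ds=2\re(a\alpha)|y_1|^2+2\re(a\beta)|y_2|^2+O(r^3),
$$
which is positive for small $r>0$. So the trajectory cannot enter a sufficiently small ball around the singular point.
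\end{proof}

In the next proof we use a direction of complex time in which $|y_1|$ and $|y_2|$ grow at the same rate, a standard device at hyperbolic singular points (cf. \cite{Gu}).

\begin{lem}\label{lem:growth}
For every small $r_0>0$ there is a constant $C$ with the following property. Let $f$ be a function on the cone over $\{0<r\leq r_0\}$, holomorphic along the orbits. Assume that $|Uf|\leq Ar^2|c|^{d+2}$, and that $|f|\leq A|c|^{d+2}$ where $r=r_0$. Then
$$|f|\leq CA\,r^2(1+|\log r|)\,|c|^{d+2}.$$
\end{lem}

\begin{proof}
Since $\alpha/\beta\notin\R$, there is $\theta\in\C$ with $\re(\alpha\theta)=\re(\beta\theta)=1$. By (\ref{eq:trace}) we have $(d+2)\re\theta=2$. Along the real flow of $dx/ds=-\theta U(x)$, equations (\ref{eq:normal}) give
$$
\frac{d}{ds}\log r=1+O(r),\qquad \frac{d}{ds}\log\big(r^2|c|^{d+2}\big)=O(r).
$$
So the trajectory of a given point reaches $\{r=r_0\}$ at a time $T\leq2\log(r_0/r)$. The integral of $r$ along it is bounded, hence $r^2|c|^{d+2}$ changes by a bounded factor. The estimate follows by integrating $Uf$ along this trajectory.
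\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:ex}

In this section we show that the field $J\in\cV_d$ of (\ref{eq:jou}) is adapted to a suitable gauge. Indices are taken modulo $3$, so that $Jx_i=x_{i+1}^d$. We denote by $p_1,p_2,p_3$ the coordinate points of $\P^2$.

\begin{ex}[The singular points of $\cJ_d$]\label{ex:sing}
Suppose that $J(x)=\nu x$ with $x\neq0$. Then $x_{i+1}^d=\nu x_i$, so $\nu$ and all the $x_i$ are nonzero. In the basis $x_i\,\partial/\partial x_i$, the endomorphism $\nu^{-1}DJ(x)$ is $d$ times a cyclic permutation. Hence
$$\alpha=1-d\,e^{2\pi\sqrt{-1}/3},\qquad\beta=\overline\alpha .$$
The number $\alpha$ is not real and has positive real part, so $J$ satisfies (S).
\end{ex}

Condition (C) will come from the following inequality.

\begin{lem}\label{lem:triangle}
Let $0<q\leq1/2$ and $\kappa=(1-q)/(1+q)$. Let $\ell_1,\ell_2,\ell_3>0$ be the sides of a possibly degenerate triangle, and set $A_i=\ell_{i+1}^q\,\ell_i/\ell_{i-1}$. Then
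$$
\sum_i\left|\ell_{i-1}^q-\kappa\,\frac{\ell_{i+1}^{1+q}}{\ell_{i-1}}\right|<\sum_iA_i .
$$
\end{lem}

\begin{proof}
For an equilateral triangle the inequality reads $1-\kappa<1$, so assume that the $\ell_i$ are not all equal. Since $|\ell_{i+1}-\ell_{i-1}|\leq\ell_i$, we have
$$\big|\ell_{i+1}^{1+q}/\ell_{i-1}-\ell_{i+1}^q\big|\leq A_i.$$
Setting $\delta_i=\ell_{i-1}^q-\kappa\ell_{i+1}^q$, it is therefore enough to prove
\begin{equation}\label{eq:delta}
\sum_i|\delta_i|<(1-\kappa)\sum_iA_i.
\end{equation}
Note that $\sum\delta_i=(1-\kappa)\sum\ell_i^q$.

Assume first that all the $\delta_i$ are nonnegative. Comparing exponents gives
\begin{equation}\label{eq:amgm}
\big(\ell_{i+1}^q\big)^{3+q^2}=A_i^{1+q^2}A_{i+1}^{1+q}A_{i-1}^{1-q}.
\end{equation}
Apply the weighted inequality of arithmetic and geometric means and sum over $i$. We get $\sum\ell_i^q\leq\sum A_i$. Equality would force the $A_i$ to be equal, and then the $\ell_i$ would be equal by (\ref{eq:amgm}). This proves (\ref{eq:delta}).

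Assume now that one of them is negative, say $\delta_2<0$. By homogeneity we may take $\ell_3=1$ and $\ell_1=e^{-s}$. Then $e^{-qs}<\kappa\leq e^{-2q}$, so $s>2$ and $|\ell_2-1|\leq e^{-s}<1/7$. Hence $\delta_1$ and $\delta_3$ are positive. Moreover
$$
2|\delta_2|=2(\kappa-e^{-qs})\leq2\kappa(qs+\log\kappa)\leq2\kappa q(s-2)\leq(1-\kappa)(s-2).
$$
It follows that
$$
\frac1{1-\kappa}\sum_i|\delta_i|\leq\sum_i\ell_i^q+s-2\leq s+\frac87 .
$$
On the other hand $A_2=\ell_2e^s\geq e^s-1>s+2$. This proves (\ref{eq:delta}).
\end{proof}

\begin{prop}\label{prop:adapted}
Set
$$N_\epsilon(x)=|x_1|^{d+1}+|x_2|^{d+1}+|x_3|^{d+1}+\epsilon\|x\|^{d+1}.$$
For every small $\epsilon>0$, the field $J$ is adapted to the gauge $u=\frac1{d+1}\log N_\epsilon$.
\end{prop}

\begin{proof}
The function $u$ is of class $C^2$ because $d+1\geq3$. It is plurisubharmonic because $N_\epsilon$ is a sum of exponentials of plurisubharmonic functions. By Example \ref{ex:sing} it remains to check (C).

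For a real function $f$ write $\cH f=J\overline Jf-|JJf|$. We have $\cH(f+g)\geq\cH f+\cH g$, and $\cH f>0$ means that the Hessian of $f$ along the orbit, in the coordinate $t$, is positive definite. Condition (C) says that $\cH N_\epsilon>0$ wherever $JN_\epsilon=0$. We first study $N_0$. Put
$$a_i=|x_i|,\qquad \rho=\frac{d+1}2,\qquad q=\frac1d,\qquad\kappa=\frac{d-1}{d+1}=\frac{1-q}{1+q}.$$

Let $x$ be a point with $x_1x_2x_3\neq0$, scaled so that $a_1a_2a_3=1$. The functions $m_i=x_{i+1}^d/x_i$ satisfy
$$
Ja_i^{d+1}=\rho\,a_i^{d+1}m_i,\qquad Jm_i=m_i(d\,m_{i+1}-m_i).
$$
Write $a_i^{d+1}m_i=\ell_i\eta_i$, with $\ell_i=a_i^da_{i+1}^d$ and $|\eta_i|=1$. At the point $x$ we have $a_i=\ell_{i+1}^{-q}$, so $m_i=\eta_i\,\ell_{i+1}^q/\ell_{i-1}$. With $A_i$ as in Lemma \ref{lem:triangle}, we find
\begin{align*}
JN_0&=\rho\sum_i\ell_i\eta_i,\qquad\qquad J\overline JN_0=\rho^2\sum_iA_i,\\
JJN_0&=\rho\sum_i\ell_i\eta_i\big((\rho-1)m_i+d\,m_{i+1}\big)
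=\rho^2\sum_i\Big(\kappa A_i\eta_i^2+(1+\kappa)\,\ell_{i-1}^q\,\eta_i\eta_{i+1}\Big).
\end{align*}
Suppose that $JN_0(x)=0$. Then the $\ell_i$ are the sides of a triangle. Substituting $\ell_i\eta_i=-\ell_{i-1}\eta_{i-1}-\ell_{i+1}\eta_{i+1}$ gives
$$
A_i\eta_i^2=-\ell_{i+1}^q\,\eta_{i-1}\eta_i-\frac{\ell_{i+1}^{1+q}}{\ell_{i-1}}\,\eta_i\eta_{i+1}.
$$
After shifting the index in the first term we obtain
$$
JJN_0=\rho^2\sum_i\Big(\ell_{i-1}^q-\kappa\,\frac{\ell_{i+1}^{1+q}}{\ell_{i-1}}\Big)\eta_i\eta_{i+1}.
$$
Lemma \ref{lem:triangle} now shows that $\cH N_0(x)>0$.

If exactly one coordinate of $x$ vanishes, then exactly one of the three terms of $JN_0$ is nonzero, so $JN_0(x)\neq0$. Thus $N_0$ satisfies the required condition outside $p_1,p_2,p_3$.

It remains to look near these points, say near $p_1$. Differentiating twice gives
$$\cH a_i^{d+1}\geq\rho\big(a_i^{d-1}|Jx_i|^2-a_i^d\,|JJx_i|\big),\qquad JJx_i=d\,x_{i+1}^{d-1}x_{i+2}^d.$$
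We sum over $i$ and keep only the positive term with $i=3$:
\begin{equation}\label{eq:corner}
\cH N_0\geq\rho\,a_3^{d-1}\Big(a_1^{2d}-d\,(a_1a_2)^{d-1}(a_1a_2+a_2a_3+a_3a_1)\Big).
\end{equation}
The last factor is positive near $p_1$, so $\cH N_0\geq0$ there. The orbit through $(1,0,0)$ is $(1,0,t)+O(t^3)$, so $\cH\|x\|^{d+1}>0$ near $p_1$. Hence $\cH N_\epsilon>0$ for all $\epsilon>0$ over a fixed open neighborhood of $\{p_1,p_2,p_3\}$. On the compact complement of this neighborhood $N_0$ satisfies the condition, and therefore so does $N_\epsilon$ for small $\epsilon$.
\end{proof}

\begin{prop}\label{prop:klein}
For small $\epsilon>0$, the Riemann surface $B$ associated with $J$ and $u$ is connected, has genus $d(d+1)/2$, and is isomorphic to the curve
$$Z=\{x_1^{d+1}x_2+x_2^{d+1}x_3+x_3^{d+1}x_1=0\}.$$
\end{prop}

\begin{proof}
Let $B_\epsilon=\{JN_\epsilon=0\}\subset\P^2$, for $\epsilon\geq0$. We first show that $B_0$ is connected. The map $[x]\mapsto[z]$, with $z_i=a_i^{d+1}m_i$, is an endomorphism of the real Lie group $(\C^*)^3/\C^*$. It is bijective on the moduli and has degree $d^2+d+1$ on the arguments, so it is a finite covering. The set $B_0\setminus\{p_1,p_2,p_3\}$ is the preimage of the thrice punctured line $z_1+z_2+z_3=0$. The fundamental group of this punctured line surjects onto that of the torus, so the preimage is connected. It accumulates at the three points $p_i$, so $B_0$ is connected.

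By the previous proof, and in particular by (\ref{eq:corner}), there is $\delta>0$ with the following property. For every unit vector $x$ over $B_0$ and every small $\epsilon\geq0$, the function $N_\epsilon$ is strictly convex on the disc $|t|\leq\delta$ of the orbit through $x$. For $\epsilon=0$ its minimum is at $t=0$. So for small $\epsilon$ it has a unique critical point in the disc, which depends continuously on $x$. This defines a continuous map $B_0\to B_\epsilon$. The map is onto: a point of $B_\epsilon$ is close to $B_0$, so $N_0$ has a local minimum at a small time along its orbit. Hence $B=B_\epsilon$ is connected, and its genus is given by Proposition \ref{prop:fatou}.

Let $n=d^2+d+1$ and $G=\{{\rm diag}(1,\zeta^{d+1},\zeta):\zeta^n=1\}$. This group multiplies each $m_i$ by $\zeta^{-1}$, so it preserves $\cJ_d$, $B$ and $Z$. It acts freely outside $p_1,p_2,p_3$, because $d$ and $d+1$ are prime to $n$. These three points lie on both $B$ and $Z$. The curve $Z$ is smooth, of the same genus as $B$. By the Hurwitz formula, $B$ and $Z$ are $G$-coverings of the sphere, totally ramified over three points.

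The group $G$ acts on $T_{p_i}B$ by the character of $x_{i+1}/x_i$, and on $T_{p_i}Z$ by the character of $x_{i+2}/x_i$. The first is the $(d+1)$-th power of the second, since $m_{i+1}/m_{i+2}$ is invariant. So the monodromies of the two coverings differ by an automorphism of $G$, and $B\cong Z$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stability of adapted foliations}\label{sec:thm}

We now prove the following result.

\begin{thm}\label{thm:stable}
Let $V_0\in\cV_d$ be adapted to a gauge. For every $V_1\in\cV_d$ close to $V_0$ there is a homeomorphism of $\P^2$, at distance $O(\|V_1-V_0\|)$ from the identity, that maps the foliation of $V_0$ to the foliation of $V_1$.
\end{thm}

Fix a small compact convex neighborhood $\cN$ of $V_0$ whose elements are all adapted to the same gauge $u$. Let $V_1\in\cN$, put $\dot V=V_1-V_0$ and $V_\lambda=V_0+\lambda\dot V$ for $\lambda\in[0,1]$, and let $\cF_\lambda$ be the foliation of $V_\lambda$. The objects of Section \ref{sec:basic} now depend on $\lambda$, which we often omit from the notation. We will construct a continuous vector field $\Xi_\lambda$ on $\P^2$ whose flow carries $\cF_0$ to $\cF_\lambda$. It need not be Lipschitz, so the uniqueness of its trajectories requires a proof.

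\subsection{The cohomological equation}

Let $g=\omega(\dot V)=\det(x,V_\lambda,\dot V)$. This is a homogeneous polynomial of degree $2d+1$.

\begin{lem}\label{lem:h}
There is a continuous function $h(\lambda,x)$ on $[0,1]\times(\C^3\setminus\{0\})$, homogeneous of degree $d+2$ in $x$, such that $dh=g\,dt$ along every orbit of $V_\lambda$. It satisfies $|h|\leq C\|\dot V\|\,\|x\|^{d+2}$, and it is of class $C^1$ near the points where $\varphi=0$.
\end{lem}

\begin{proof}
We integrate $g\,dt$ along the descent:
$$
h(\lambda,x)=-\int_0^\infty(g\tau)(\Phi_sx)\,ds .
$$
We have $|g\tau|\leq C\|\dot V\|\,\sigma e^{(d+2)u}$. By (\ref{eq:decay}) the integral converges locally uniformly in $(\lambda,x)$ and satisfies the stated bound. The homogeneity is that of $g\tau$.

Let $L$ be an orbit over $D$. It is simply connected, and $h(x)=\int_b^xg\,dt$, where $b$ is the unique critical point of $u$ on $L$. So $dh=g\,dt$ on $L$. Near a zero of $\varphi$, the implicit function theorem shows that the time from $x$ to $b$ is a $C^1$ function of $(\lambda,x)$. Hence $h$ is of class $C^1$ there.

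Now let $L$ be any other orbit, so that $\sigma\geq\sigma_0$ on $L$. Reparametrize the descent on $L$ as a flow $\Psi_a$ with $u\circ\Psi_a=u-a$. Let $\gamma$ be a compact arc from $x$ to $y$ in a level curve of $u|_L$. The flux of the gradient of $u$ through $\Psi_a\gamma$ is $2\int_{\Psi_a\gamma}|\varphi|\,|dt|$. Since $u|_L$ is subharmonic, Green's formula shows that this flux does not increase with $a$. On $L$ we have $|g|\leq C\sigma_0^{-1}e^{(d+2)u}|\varphi|$. Therefore
$$
\int_{\Psi_a\gamma}g\,dt=O\big(e^{-(d+2)a}\big).
$$
Apply Cauchy's theorem to the rectangle swept out by $\gamma$, and let $a\to\infty$. We get $h(y)-h(x)=\int_\gamma g\,dt$. The same identity holds along arcs of descent trajectories, by definition of $h$. Nearby points of $L$ are joined by one short arc of each kind, so $dh=g\,dt$ on $L$.
\end{proof}

The singular points $o_j(\lambda)$ of $\cF_\lambda$ depend analytically on $\lambda$. Choose a smooth vector field $Y_\lambda$ on $\P^2$ that equals the constant field $do_j/d\lambda$ in a fixed affine chart around each $o_j$. Using fixed cut-off functions, it depends smoothly on $\lambda$ and has size $O(\|\dot V\|)$.

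For a vector field $\xi$ on $\P^2$, the function $\omega(\xi)$ is defined by lifting $\xi$ to $\C^3\setminus\{0\}$, and it is homogeneous of degree $d+2$. At the regular points of $\cF_\lambda$ we define $\Xi_\lambda$ by the conditions
\begin{equation}\label{eq:Xi}
\omega(\Xi_\lambda)=h,\qquad \Xi_\lambda-Y_\lambda\ \mbox{ is orthogonal to }\cF_\lambda,
\end{equation}
using the Fubini--Study metric. At the singular points we set $\Xi_\lambda=Y_\lambda$.

\begin{lem}\label{lem:Xi}
The field $\Xi$ is continuous on $[0,1]\times\P^2$ and has size $O(\|\dot V\|)$. The curves $o_j(\lambda)$ are trajectories of $\Xi$, and no other trajectory meets them.
\end{lem}

\begin{proof}
Only a neighborhood of a singular point needs attention, and we use the notation of Subsection \ref{sub:local}. Lift $Y$ there to a holomorphic field commuting with $R$, and put $f=h-\omega(Y)$. By Lemmas \ref{lem:omega} and \ref{lem:h}, the function $f$ is holomorphic along the orbits and
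$$
Vf=\omega\big(\dot V+[Y,V]\big)=\omega\big([\partial_\lambda+Y,V]\big).
$$
The field $\partial_\lambda+Y$ commutes with $R$ and is tangent to the family of lines over $o_j(\lambda)$. On these lines $V$ is proportional to $R$, hence so is $[\partial_\lambda+Y,V]$. Since $\omega(R)=0$ and $\omega$ vanishes on these lines, we get $|Uf|\leq C\|\dot V\|r^2|c|^{d+2}$. So Lemma \ref{lem:growth} applies to $f$.

The singular point is nondegenerate, so the norm of $\omega$ on the unit sphere is comparable to $r$. We conclude that
$$
|\Xi-Y|\leq C\|\dot V\|\,r\,(1+|\log r|).
$$
This proves the first assertion. The distance $r(\lambda)$ from a trajectory to $o_j(\lambda)$ satisfies $|dr/d\lambda|\leq Cr(1+|\log r|)$ while it is small. Since $\int_0 dr/(r(1+|\log r|))$ diverges, this distance is either identically zero or never zero.
\end{proof}

Near a regular point of $\cF_{\lambda_0}$, choose local coordinates $(z,w)$, depending analytically on $\lambda$, in which the plaques of $\cF_\lambda$ are the level sets of $w$. Along a trajectory of $\Xi$ the derivative of $w$ is
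$$k=\partial_\lambda w+dw(\Xi).$$

\begin{lem}\label{lem:transverse}
The function $k$ depends only on $(\lambda,w)$. The trajectories of $\Xi$ are the solutions of a system
\begin{equation}\label{eq:system}
\frac{dw}{d\lambda}=k(\lambda,w),\qquad
\frac{dz}{d\lambda}=a_0(\lambda,z,w)+a_1(\lambda,z,w)\,k(\lambda,w),
\end{equation}
where $a_0$ and $a_1$ are smooth.
\end{lem}

\begin{proof}
On the cone write $\omega=m\,dw$, with $m$ holomorphic and nowhere zero. By Lemma \ref{lem:omega} we have $Vm=0$. Differentiating $V_\lambda w=0$ with respect to $\lambda$ gives
$$V(m\,\partial_\lambda w)=-m\,dw(\dot V)=-g.$$
So $mk=m\,\partial_\lambda w+h$ is locally constant along the orbits, and so is $k$. The form of the second equation follows from (\ref{eq:Xi}).
\end{proof}

We call $dw/d\lambda=k(\lambda,w)$ the {\it transverse equation}. Another first integral $\tilde w=\Gamma(\lambda,w)$ gives $\tilde k=\partial_\lambda\Gamma+k\,\partial_w\Gamma$. Hence $\Gamma$ maps solutions to solutions. The same is then true of the holonomy maps of $\cF_\lambda$ along a path in a leaf of $\cF_{\lambda_0}$, for $\lambda$ near $\lambda_0$.

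Fix $\lambda_0\in[0,1]$ and a regular point $p$ of $\cF_{\lambda_0}$. We will show that the solution of the transverse equation with initial condition given by $(\lambda_0,p)$ is locally unique. In the two cases below, $B$, $D$ and $\Phi_s$ are those of $V_{\lambda_0}$.

\subsection{Case I: the point $p$ lies in $D$}

\begin{prop}\label{prop:caseI}
If $p\in D$, the transverse equation has a locally unique solution through $(\lambda_0,p)$.
\end{prop}

\begin{proof}
The leaf of $p$ meets $B$. By holonomy we may assume that $p\in B$. There $h$ is of class $C^1$ by Lemma \ref{lem:h}, hence so is $k$.
\end{proof}

\subsection{Case II: the point $p$ does not lie in $D$}

In this case the expansion of the holonomy takes the place of regularity.

\begin{prop}\label{prop:caseII}
If $p\notin D$, the transverse equation has a locally unique solution through $(\lambda_0,p)$.
\end{prop}

\begin{proof}
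Let $K$ be the closure of $\{\Phi_sp:s\geq0\}$. It is disjoint from $D$, and by Lemma \ref{lem:repel} it consists of regular points. For $p'\in K$, consider the projective line through $p'$ orthogonal to $\cF_{\lambda_0}$. Take on it an affine coordinate $\zeta$ that vanishes at $p'$ and in which the Fubini--Study metric has its standard form.

There is $\delta_0>0$, independent of $p'$, such that the disc $\Sigma_{p'}=\{|\zeta|\leq\delta_0\}$ is transverse to $\cF_\lambda$ for $|\lambda-\lambda_0|\leq\delta_0$. Extend $\zeta$ to a first integral of $\cF_\lambda$. This gives a transverse equation $d\zeta/d\lambda=k_{p'}(\lambda,\zeta)$, and by compactness $|k_{p'}|\leq M$ for some $M\geq1$ independent of $p'$.

For $T>0$, let $\Gamma_{p'}(\lambda,\cdot)$ be the holonomy of $\cF_\lambda$ from $\Sigma_{p'}$ to $\Sigma_{\Phi_Tp'}$ along the path $(\Phi_sp')_{0\leq s\leq T}$. Note that $\Gamma_{p'}(\lambda_0,0)=0$. For $[x]\in K$, the component normal to $\cF_{\lambda_0}$ of the projection of a vector $\xi$ at $x$ has length comparable to $|\omega_x(\xi)|\,e^{-(d+2)u(x)}$. The form $\omega$ is invariant under the flow of $V_{\lambda_0}$, and $\sigma\geq\sigma_0$ on $K$. So (\ref{eq:du}) gives
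$$
|\partial_\zeta\Gamma_{p'}(\lambda_0,0)|\geq C^{-1}e^{2(d+2)\sigma_0^2T},
$$
with $C$ independent of $p'$ and $T$. Fix $T$ so that the right hand side is at least $3$. By compactness there is $0<\delta<\delta_0$ such that, for all $p'\in K$ and $|\lambda-\lambda_0|\leq\delta$, the map $\Gamma_{p'}(\lambda,\cdot)$ is defined on $\{|\zeta|\leq\delta\}$ and multiplies distances there by at least $2$.

Let $\zeta_1,\zeta_2$ be two solutions on $\Sigma_p$ that vanish at $\lambda_0$. Restrict them to an interval $I$ containing $\lambda_0$ on which $|\lambda-\lambda_0|\leq\delta/M$. They are bounded by $\delta$ on $I$, so we can apply $\Gamma_p$. Their images are solutions on $\Sigma_{\Phi_Tp}$ that vanish at $\lambda_0$, so they too are bounded by $\delta$ on $I$. Repeating this $j$ times gives
$$2^j\,|\zeta_1(\lambda)-\zeta_2(\lambda)|\leq2\delta\qquad\mbox{for all }\lambda\in I.$$
Since $j$ is arbitrary, $\zeta_1=\zeta_2$ on $I$.
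\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Propositions \ref{prop:caseI} and \ref{prop:caseII}, the first equation of (\ref{eq:system}) has unique solutions. Once $w(\lambda)$ is known, the second equation is Lipschitz in $z$. Together with Lemma \ref{lem:Xi}, this shows that through each point of $[0,1]\times\P^2$ there passes only one trajectory of $\Xi$.

A continuous time dependent vector field with unique trajectories on a compact manifold generates an isotopy of homeomorphisms \cite[Chapters II and V]{Ha}. Call this isotopy $H_\lambda$. It maps the singular set of $\cF_0$ onto that of $\cF_\lambda$. Cover the trajectory of a regular point by finitely many charts as in Lemma \ref{lem:transverse}. In each of them the evolution of $w$ does not depend on $z$. So $H_1$ maps a small plaque of $\cF_0$ into a plaque of $\cF_1$, and the same argument applies to $H_1^{-1}$. Hence $H_1$ maps leaves onto leaves. Its distance to the identity is $O(\|\dot V\|)$ by Lemma \ref{lem:Xi}.
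\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
By Proposition \ref{prop:adapted} and Remark \ref{rem:open}, the field $J$ and all nearby elements of $\cV_d$ are adapted to the same gauge. Theorem \ref{thm:stable} gives the first assertion, and Proposition \ref{prop:fatou} gives the fibration $D\to B$.

The surface $B$ is the zero set of a transverse section that varies continuously with $V$ in the $C^1$ topology. So its topological type is locally constant. Its connectedness, its genus and the last assertion therefore follow from Proposition \ref{prop:klein}. Finally, a dense leaf would meet $D$. It would then be a fiber of $D\to B$, and a fiber is not dense in $D$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
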